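\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\ }

\title[Markovian actions and smooth Anosov flows]{From Markovian actions to smooth Anosov flows and to pseudo-Anosov flows}
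\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that every strong Markovian action on a bifoliated plane comes from a topological pseudo-Anosov flow on a closed $3$-manifold, and that each of its strong Markovian families lifts to a Markov partition. Prong singularities are allowed, and no orientability, transitivity or corner condition is assumed. When the foliations are non-singular, the flow can be chosen to be a $C^\infty$ Anosov flow. It follows that every topological Anosov flow on a closed $3$-manifold, transitive or not, is orbitally equivalent to a smooth Anosov flow.
\end{abstract}

\maketitle

\section{Introduction}

By results of T.~Barbot, S.~Fenley and L.~Mosher \cite{Ba,Fe,FM}, the orbits of a pseudo-Anosov flow on a closed $3$-manifold $M$, lifted to the universal cover, form a plane. This plane carries two transverse, possibly singular, foliations and an action of $\pi_1(M)$, and these data determine the flow up to orbital equivalence. This leads to the following problem.

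\begin{ques}
Which group actions on a bifoliated plane come from a pseudo-Anosov flow on a closed $3$-manifold? Which ones come from a smooth Anosov flow?
\end{ques}

I.~Iakovoglou \cite{Ia2,Ia3} proposed a combinatorial answer. A faithful action of a torsion-free group is \emph{strong Markovian} if it preserves a \emph{strong Markovian family}, that is, a family of rectangles which behaves like the projection of a Markov partition (Definition~\ref{d.family}). F.~B\'eguin and I.~Iakovoglou \cite{BI} proved that an orientation preserving strong Markovian action on a non-singular bifoliated plane comes from a \emph{topological} Anosov flow. They also showed that the family comes from a Markov partition, provided that it satisfies a corner condition. Our main theorem removes the three hypotheses and, in the non-singular case, produces a smooth flow.

\begin{theorem}\label{t.main}
Let $(\cP,\cF^s,\cF^u)$ be a bifoliated plane, possibly with prong singularities. Let $\rho:G\to\mathrm{Homeo}(\cP)$ be a strong Markovian action, and let $\cR$ be any strong Markovian family of $\rho$. There exist a closed $3$-manifold $M$, a topological pseudo-Anosov flow $\Phi$ on $M$ and a reduced Markov partition $\mathcal M$ of $\Phi$ such that:
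\begin{enumerate}
\item there is a homeomorphism $h$ from $\cP$ to the bifoliated plane of $\Phi$ sending $\cF^s$ and $\cF^u$ to the stable and unstable foliations;
\item $h$ conjugates $\rho$ to the action of $\pi_1(M)$, through an isomorphism $G\to\pi_1(M)$;
\item $h(\cR)$ is the projection of $\mathcal M$;
\item if $\cF^s$ and $\cF^u$ have no singularities, then $\Phi$ is an Anosov flow generated by a $C^\infty$ vector field.
\end{enumerate}
\end{theorem}

Since orbit space actions are known to be strong Markovian (Theorem~\ref{t.iak}), we obtain two consequences.

\begin{coro}\label{c.smooth}
Every topological Anosov flow on a closed $3$-manifold is orbitally equivalent to a $C^\infty$ Anosov flow.
\end{coro}

\begin{coro}\label{c.iff}
An action on a bifoliated plane comes from a topological pseudo-Anosov flow on a closed $3$-manifold if and only if it is strong Markovian. It comes from a smooth Anosov flow if and only if, in addition, the foliations are non-singular.
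\end{coro}

Let us comment on these statements. First, Corollary~\ref{c.smooth} was proved for transitive flows by M.~Shannon \cite{Sh}. His proof relies on Birkhoff sections, which only transitive flows possess, and the non-transitive case is recorded as open in \cite{BI}. Next, Item~(3) shows that every strong Markovian family is the projection of a Markov partition, as was conjectured for Anosov flows in \cite{Ia0}. Our conventions on Markov partitions and on the return axiom are explained in Remarks~\ref{r.partition} and~\ref{r.return}. Finally, in the singular case our flow is only topological. We do not construct a smooth model there; for transitive flows this was done by I.~Agol and C.~C.~Tsang \cite{AT}.

The proof has two parts. In Sections~\ref{s.manifold} and~\ref{s.flow} we measure time along an orbit by a weighted count of the rectangles that it has crossed. The count is infinite, but the difference of two such counts is finite, as for the index of two commensurable sets. This yields an action of $G$ on $\cP\times\RR$, by a construction which is insensitive to orientations and to singularities. In Sections~\ref{s.C1} and~\ref{s.smooth} we use a similar count as the logarithmic Radon--Nikodym cocycle of a family of measures on the leaves. These measures define an invariant $C^1$ structure on $\cP$.

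Several earlier works treat the reconstruction problem under dynamical hypotheses. T.~Barthelm\'e, S.~Fenley and K.~Mann \cite{BFM}, and H.~Baik, C.~Wu and B.~Zhao \cite{BWZ}, assume that a leafwise orientation is preserved, which excludes odd prongs. K.~Mann and S.~Taylor \cite{MT} allow odd prongs for transitive, orientation preserving actions. The extension of \cite{BI} to singular foliations, for orientation preserving actions, is announced in \cite{BI,Ia3}, and the removal of the corner condition is announced in \cite{BI}. The constructions of \cite{BFM,BI} use a space of oriented stable segments, which plays no role here.

The idea of building a differentiable structure from Gibbs measures is due to E.~Cawley \cite{Ca}, and was adapted to transitive smooth Anosov flows by M.~Asaoka \cite{As}. See also R.~Potrie's survey \cite{Po} for its relation to Shannon's theorem. We also borrow Sinai's reduction to potentials that depend on one half of the orbit \cite{Bo}, and D.~Hart's averaging argument \cite{Ha}. Our treatment of non-transitivity is modelled on the Bowen--Ruelle characterization of attractors by vanishing pressure \cite{BR}.

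\section{Preliminaries}

\subsection{Bifoliated planes}
A \emph{bifoliated plane} $(\cP,\cF^s,\cF^u)$ is a plane with two transverse $C^0$ foliations. They may have a closed discrete set of common $p$-prong singularities, with $p\geq3$ (see \cite[Section~2.1]{Ia3}). We use two classical facts \cite[Proposition~2.63]{Ia2}:
\begin{enumerate}[label=(P\arabic*)]
\item no leaf contains a simple closed curve;
\item a leaf of $\cF^s$ meets a leaf of $\cF^u$ at most once.
\end{enumerate}

A \emph{rectangle} is an embedded copy of $[0,1]^2$ on which $\cF^s$ and $\cF^u$ restrict to the horizontal and vertical foliations. Its boundary may contain singular points. We write $\partial^sR$ and $\partial^uR$ for the unions of the horizontal and of the vertical sides of $R$. A \emph{vertical} (resp. \emph{horizontal}) \emph{strip} of $R$ is a subrectangle which is a union of vertical (resp. horizontal) leaves of $R$.

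The leaves through a point $x$ cut a small neighborhood of $x$ into $2p$ closed sectors, where $p=2$ if $x$ is regular. Their germs are called the \emph{germs at $x$}. Two of them are \emph{adjacent} if they share a half-leaf. Every rectangle containing $x$ contains a germ at $x$. Two rectangles \emph{overlap} if their interiors meet, or equivalently if they contain a common germ.

We write $S\prec R$ if $S\cap R$ is a proper vertical strip of $R$ and a proper horizontal strip of $S$. In that case, for $x\in S\cap R$, the horizontal leaf of $x$ in $S$ lies in $R$, and the vertical leaf of $x$ in $R$ lies in $S$.

\subsection{Pseudo-Anosov flows and Markov partitions}

\begin{defi}\label{d.flow}
A continuous flow $\Phi$ without fixed points on a closed $3$-manifold $M$ is a \emph{topological pseudo-Anosov flow} if:
\begin{enumerate}
\item it preserves each leaf of two transverse $2$-dimensional foliations $F^s,F^u$, which may have prong singularities along finitely many periodic orbits;
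\item for $y\in F^s(x)$ (resp. $y\in F^u(x)$) there is an increasing homeomorphism $h$ of $\RR$ with $\dist(\Phi^tx,\Phi^{h(t)}y)\to0$ as $t\to+\infty$ (resp. $t\to-\infty$);
\item for every $\epsilon>0$ there is $\delta>0$ with the following property: if $h$ is an increasing homeomorphism of $\RR$ fixing $0$ and $\dist(\Phi^tx,\Phi^{h(t)}y)<\delta$ for all $t$, then $y=\Phi^sx$ with $|s|<\epsilon$.
\end{enumerate}
If there are no singular orbits, $\Phi$ is a \emph{topological Anosov flow}.
\end{defi}

The lifted flow $\widetilde\Phi$ makes $\widetilde M$ a principal $\RR$-bundle over a bifoliated plane, \emph{the bifoliated plane of $\Phi$}, on which $\pi_1(M)$ acts \cite{Ba,Fe,FM,Ia2}. A \emph{transverse rectangle} is the image of a continuous section of this bundle over a rectangle.

\begin{defi}\label{d.partition}
A \emph{Markov partition} of $\Phi$ is a family of transverse rectangles in $\widetilde M$, permuted freely and with finitely many orbits by $\pi_1(M)$, such that:
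\begin{enumerate}
\item their interiors are pairwise disjoint;
\item every sufficiently long orbit segment meets one of them;
\item the strictly positive (resp. negative) orbit of the stable (resp. unstable) boundary of one of them meets none of their interiors.
\end{enumerate}
It is \emph{reduced} if none of them can be pushed along the flow into another one.
\end{defi}

\begin{rema}\label{r.partition}
In $M$ this gives finitely many rectangles whose interiors are embedded and disjoint. As is usual for surface homeomorphisms, we allow the boundary of a rectangle to touch itself in $M$. In \cite{BI} the rectangles are defined as embedded disks of $M$, but the construction there also separates only their interiors.
\end{rema}

\subsection{Strong Markovian families}
Let $\rho$ be an action of a group $G$ on $\cP$ by homeomorphisms preserving each of the two foliations. We write $gx$ for $\rho(g)(x)$.

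\begin{defi}\label{d.family}
A $G$-invariant set $\cR$ of rectangles is a \emph{strong Markovian family} if:
\begin{enumerate}[label=(M\arabic*)]
\item it consists of finitely many orbits;
\item if two distinct $R,S\in\cR$ overlap, then $R\prec S$ or $S\prec R$;
\item every germ lies in a member of $\cR$, and if a germ $q$ lies in $R\in\cR$, then it lies in some $S,S'\in\cR$ with $S\prec R\prec S'$;
\item if $R_0\succ R_1\succ\cdots$ (resp. $R_0\prec R_1\prec\cdots$) in $\cR$, then $\bigcap_iR_i$ is a vertical (resp. horizontal) leaf of $R_0$.
\end{enumerate}
The action is \emph{strong Markovian} if it is faithful, $G$ is torsion-free, and such a family exists.
\end{defi}

\begin{rema}\label{r.return}
The formal return axiom of \cite{BI,Ia3} only mentions one triple $S\prec R\prec S'$ for each germ. It is used there in the form (M3), which is contained in their lemma on the existence of predecessors and successors. This reading is necessary. Indeed, three consecutive iterates of a Markov partition of a suitable linear Anosov map of $\mathbb T^2$ lift to a family which satisfies the weaker axioms for the group $\ZZ^2$ of translations.
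\end{rema}

The next result is used only for the two corollaries.

\begin{theorem}[Iakovoglou]\label{t.iak}
The action of the fundamental group on the bifoliated plane of a topological pseudo-Anosov flow on a closed $3$-manifold is strong Markovian.
\end{theorem}

The family is the projection of a reduced Markov partition. See \cite{Ia1} for the existence of Markov partitions, \cite[Proposition~3.15 and Remark~3.30]{Ia2} for the projection, and \cite[Sections~2.3 and~2.4]{BI} for the statement in the Anosov case. The manifolds in \cite{Ia2} are orientable. If $M$ is not, one applies \cite{Ia2} to the lift of a partition of $M$ to the orientation cover; the resulting family is invariant under all of $\pi_1(M)$.

\medskip
From now on we fix $\rho$ and $\cR$ as in Theorem~\ref{t.main}. The letters $A,B,R,S,T$ denote members of $\cR$. The following two lemmas are essentially in \cite{Ia2,Ia3} for orientation preserving actions, and we include their short proofs. Set $[S,R]=\{T: S\preceq T\preceq R\}$, and let $\cR_q$ be the set of members of $\cR$ containing the germ $q$.

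\begin{lemm}\label{l.order}
\begin{enumerate}
\item The relation $\prec$ is a strict partial order on $\cR$. If $S\preceq R$, then $[S,R]$ is finite and totally ordered, and its members contain $S\cap R$. The \emph{distance} $d(S,R)=\#[S,R]-1$ is additive along chains.
\item If $q$ is a germ at $x$, then $\cR_q$ is order-isomorphic to $\ZZ$, it contains $[S,R]$ whenever it contains $S$ and $R$, and the intersection of its members is $\{x\}$.
\item For $n\geq1$, the rectangles $S\prec R$ with $d(S,R)=n$ are finite in number, and they cut $R$ into at least two vertical strips with disjoint interiors. Likewise, the $S\succ R$ with $d(R,S)=n$ cut $R$ into horizontal strips.
\end{enumerate}
\end{lemm}

\begin{proof}
If $S\prec T\prec R$, then $S$ and $R$ meet $T$ along a vertical and a horizontal strip, so they overlap. Comparing the horizontal leaves through a common interior point and using (M2), we get $S\prec R$ and $S\cap R\subset T$. Hence the members of $[S,R]$ pairwise overlap, and $[S,R]$ is totally ordered. If it were infinite, it would contain an infinite monotone sequence with intersection containing $S\cap R$, contrary to (M4). This proves (1), and (2) follows using (M2)--(M4).

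Two distinct rectangles $S\prec R$ with $d(S,R)=1$ are not comparable, so they do not overlap. By (2), every germ in $R$ lies in one of them. By compactness they are finite in number, and there are at least two because the strips are proper. Item (3) follows by induction on $n$.
\end{proof}

We call $S$ a \emph{predecessor} of $R$, and $R$ a \emph{successor} of $S$, when $S\prec R$. They are \emph{immediate} when $d(S,R)=1$.

A \emph{patch} of a compact set $K$ is a finite subset of $\cR$ such that every germ at a point of $K$ lies in one of its members. Patches exist by (M3), since rectangles containing all the germs at $x$ also contain all the germs at nearby points. In particular, by Lemma~\ref{l.order}, $\cR$ is countable.

Let $I_R$ be the interval of vertical leaves of $R$. For $S\prec R$ we regard $I_S$ as a subinterval of $I_R$. By (M4) there is a homeomorphism $I_R\to[0,1]$, unique up to reflection, for which the immediate predecessors of each $S\preceq R$ cut $I_S$ into intervals of equal length. Doing the same with successors and horizontal leaves, we obtain the \emph{natural coordinates} $R\to[0,1]^2$. By construction:
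\begin{itemize}
\item each $g:R\to gR$ is a product of reflections in these coordinates;
\item the change of coordinates between overlapping rectangles is affine;
\item if $S\preceq R$, then $S\cap R$ has width at most $2^{-d(S,R)}$ in $R$ and height at most $2^{-d(S,R)}$ in $S$.
\end{itemize}

\begin{lemm}\label{l.free}
The group $G$ acts freely on $\cR$. In particular it is countable.
\end{lemm}

\begin{proof}
Suppose that $gR=R$. Then $h=g^2$ is the identity on $R$.

We claim that if $h$ preserves a germ $q$ at $x$, and other fixed points of $h$ accumulate on $x$ within $q$, then $h$ is the identity on $q$. Take $S\in\cR_q$. It contains a fixed point $y\neq x$, so $y\in h^nS$ for all $n\in\ZZ$. By Lemma~\ref{l.order}(2), $hS=S$. In natural coordinates $h|_S$ is a product of reflections which preserves a germ, so it is the identity.

Let $O\neq\emptyset$ be the interior of the fixed point set of $h$, and let $x\in\overline O$. The set $O$ accumulates on $x$ in the interior of some germ $q$. So $hq=q$, and $h$ is the identity on $q$. The claim then applies to the germs adjacent to $q$, and by going around $x$ we get $x\in O$. Thus $O=\cP$. Since $\rho$ is faithful and $G$ is torsion-free, $g$ is trivial.
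\end{proof}

We may therefore make equivariant choices by choosing on one rectangle in each orbit. Moreover, the pairs at bounded distance form finitely many orbits. Below, $C$ and $O(1)$ denote constants and bounded quantities whose bounds do not depend on the rectangles or points under consideration.

\section{From a strong Markovian action to a closed $3$-manifold}\label{s.manifold}

In this section we construct a free, properly discontinuous and cocompact action of $G$ on $\cP\times\RR$ which covers $\rho$.

\subsection{Separating the past from the future}
For finite subsets $\cA,\cB\subset\cR$, consider the compact sets
$$E^-(\cA,\cB)=\bigcup_{\substack{A\in\cA,\ B\in\cB\\ B\preceq A}}A\cap B,\qquad E^+(\cA,\cB)=\bigcup_{\substack{A\in\cA,\ B\in\cB\\ B\succeq A}}A\cap B.$$

\begin{prop}\label{p.separation}
For all but finitely many $g\in G$, the sets $E^-(\cA,g\cB)$ and $E^+(\cA,g\cB)$ are disjoint.
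\end{prop}

\begin{proof}
Choose patches $\cA_1\supset\cA$ of $\bigcup\cA$, $\cA_2\supset\cA_1$ of $\bigcup\cA_1$, and $\cB_1\supset\cB$ of $\bigcup\cB$. By (P1), two sides lying in the same leaf have connected intersection. So there is $\ell>0$ such that any non-degenerate intersection of sides of two members of $\cB_1$ has length at least $\ell$ in the natural coordinates of both. Choose $N$ larger than the distance between any two comparable members of $\cA_2$, or of $\cB_1$, and such that $2^{-N}\#\cA_2<\ell$.

By Lemmas~\ref{l.order} and~\ref{l.free}, for all but finitely many $g$, any comparable $A\in\cA_2$ and $B\in g\cB_1$ are at distance at least $N$. Fix such a $g$. By additivity of $d$,
\begin{equation}\label{e.nochain}
\text{there is no chain } A\preceq B\preceq A' \text{ and no chain } B\preceq A\preceq B'
\end{equation}
with $A,A'\in\cA_2$ and $B,B'\in g\cB_1$.

Assume that $x$ lies in both sets. Each germ $q$ at $x$ lies in some $A\in\cA_1$ and some $B\in g\cB_1$. Call $q$ \emph{negative} if $B\prec A$ and \emph{positive} if $A\prec B$. By \eqref{e.nochain}, this does not depend on the choice of $A$ and $B$. Both signs occur at $x$. Hence there are adjacent germs $q\subset A\cap B$ and $q'\subset A'\cap B'$ with $B\prec A$ and $A'\prec B'$, where $A,A'\in\cA_1$ and $B,B'\in g\cB_1$.

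If $B$ contained $q'$ we would have $A'\prec B\prec A$, which is excluded. Similarly, $B'$ does not contain $q$. So the half-leaf shared by $q$ and $q'$ runs along a side of $B$ and along a side of $B'$. Let $k$ be the intersection of these two sides. It has length at least $\ell$ in $B$ and in $B'$.

Suppose that $k$ is horizontal. Since $B\prec A$, we have $k\subset A$. Each point of $k$ is the base point of a germ contained in $B'$, and this germ lies in some $A''\in\cA_2$. As $A'\prec B'$, \eqref{e.nochain} forces $A''\prec B'$. Thus $k$ is covered by at most $\#\cA_2$ vertical strips of $B'$ of width at most $2^{-N}$. This contradicts the choice of $N$.

If $k$ is vertical, then $k\subset A'$. The same argument covers $k$ by at most $\#\cA_2$ horizontal strips $B\cap A''$ of $B$, of height at most $2^{-N}$, and we get the same contradiction.
\end{proof}

\subsection{Weights and cuts}
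Choose equivariantly, for each $T\in\cR$, a compact neighborhood $K_T$ of $T$ and a patch $\cN(T)$ of $K_T$ which contains $T$. By (M1) and Lemma~\ref{l.free} there is $N_1$ such that each $S$ belongs to at most $N_1$ of the sets $\cN(T)$, and comparable members of one $\cN(T)$ are at distance at most $N_1$. We abbreviate $E^\pm(\{R\},\cN(T))$ to $E^\pm(R,T)$. Notice that
\begin{equation}\label{e.cover}
R\cap K_T\subset E^-(R,T)\cup E^+(R,T).
\end{equation}

\begin{defi}
A \emph{weight} is a family $\beta=(\beta_T)_{T\in\cR}$ of continuous functions $\cP\to\RR$ such that $\beta_T$ is supported in $K_T$ and $\beta_{gT}(gx)=\beta_T(x)$. It is \emph{positive} if each $\beta_T$ is non-negative and is at least $1$ on $T$.

A \emph{cut} is a family $\theta=(\theta_T)_{T\in\cR}$ of continuous functions $\cP\to[0,1]$ such that, for each $R\in\cR$, all but finitely many $T$ satisfy
\begin{equation}\label{e.cut}
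\theta_T=1\ \text{ on }E^-(R,T),\qquad \theta_T=0\ \text{ on }E^+(R,T).
\end{equation}
\end{defi}

One should read $\theta_T(x)=1$ as saying that the orbit over $x$ has already gone past $T$.

\begin{lemm}\label{l.cut}
Cuts exist. If $\cP$ carries a $C^1$ structure, then the functions $\theta_T$ can be chosen of class $C^1$.
\end{lemm}

\begin{proof}
Enumerate $\cR=\{A_1,A_2,\dots\}$ and set $\cA_n=\{A_1,\dots,A_n\}$. For $T=A_k$, let $n(T)$ be the largest $n\in\{0,\dots,k\}$ for which the two sets $E^\pm(\cA_n,\cN(T))$ are disjoint. Let $\theta_T$ be equal to $1$ on $E^-(\cA_{n(T)},\cN(T))$ and to $0$ on $E^+(\cA_{n(T)},\cN(T))$. The sets $\cN(T)$ are translates of finitely many finite sets, so $n(A_k)\to\infty$ by Proposition~\ref{p.separation}.
\end{proof}

The group $G$ acts on cuts by $(g\theta)_{gT}(gx)=\theta_T(x)$. If $\theta,\theta'$ are cuts and $\beta$ is a weight, then by \eqref{e.cover} all but finitely many of the functions $\beta_T(\theta'_T-\theta_T)$ vanish on a given $R$. So their sum is locally finite.

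Fix a weight $\beta$ and a cut $\theta$. Choose cuts $\theta^R$ with $\theta^{gR}=g\theta^R$, by setting $\theta^R=\theta$ for one rectangle in each orbit. Define continuous functions on $\cP$ by
\begin{equation}\label{e.defc}
\tau_R=\sum_T\beta_T\,(\theta^R_T-\theta_T),\qquad c_g=\sum_T\beta_T\,\big(\theta_T-(g^{-1}\theta)_T\big).
\end{equation}
Reindexing the sum which defines $\tau_{gR}$ gives
\begin{equation}\label{e.equiv}
\tau_{gR}(gx)=\tau_R(x)+c_g(x).
\end{equation}
In particular $c_{gh}(x)=c_g(hx)+c_h(x)$, and the differences $\tau_R-\tau_S$ are equivariant. For $S\preceq R$, let
$$b_{SR}=\sum_{T\,:\ \cN(T)\cap[S,R]\neq\emptyset}\beta_T .$$

\begin{lemm}\label{l.count}
On $S\cap R$ we have $\tau_R-\tau_S=b_{SR}+O(1)$. If $\beta$ is positive, then on $S\cap R$
\begin{equation}\label{e.growth}
d(S,R)-C\leq\tau_R-\tau_S\leq C\,(d(S,R)+1).
\end{equation}
\end{lemm}

\begin{proof}
The number of $T$ for which $\theta^R$ violates \eqref{e.cut} with respect to $R$ depends only on the orbit of $R$. So, at the cost of a bounded error, we may discard these $T$ and the corresponding ones for $S$.

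Let $x\in S\cap R$, let $q\subset S\cap R$ be a germ at $x$, and consider a remaining $T$ with $x\in K_T$. If $\cN(T)$ meets $[S,R]$, then $x\in E^-(R,T)\cap E^+(S,T)$, so $\theta^R_T(x)-\theta^S_T(x)=1$. Otherwise, a member of $\cN(T)$ containing $q$ is a predecessor of $S$ or a successor of $R$, and $\theta^R_T(x)=\theta^S_T(x)$. This proves the first assertion.

The sum $b_{SR}$ has at most $N_1(d(S,R)+1)$ terms, and they include those with $T\in[S,R]$. This gives \eqref{e.growth}.
\end{proof}

\subsection{Proper discontinuity and cocompactness}\label{ss.W}
Assume that $\beta$ is positive. We let $G$ act on $W=\cP\times\RR$ by
$$g(x,t)=(gx,\ t+c_g(x)).$$
This action commutes with the flow $\widetilde\Phi^s(x,t)=(x,t+s)$. For $a>0$ consider the compact boxes
$$D_R(a)=\{(x,t): x\in R,\ |t-\tau_R(x)|\leq a\}.$$
By \eqref{e.equiv} we have $gD_R(a)=D_{gR}(a)$.

\begin{prop}\label{p.proper}
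For every $a$, the family $(D_R(a))_{R\in\cR}$ is locally finite. There is $a_0$ such that, for every germ $q$ at a point $x$, the boxes $D_R(a_0)$ with $R\in\cR_q$ cover $\{x\}\times\RR$. The action of $G$ on $W$ is free, properly discontinuous and cocompact.
\end{prop}

\begin{proof}
Let $K\subset\cP$ be compact, with patch $\cA$, and let $J$ be a compact interval. If $D_R(a)$ meets $K\times J$ above $x$, then $R$ shares a germ at $x$ with some $A\in\cA$. The quantity $|\tau_R(x)-\tau_A(x)|$ is bounded in terms of $a$, $J$ and $\cA$. By \eqref{e.growth} the distance between $R$ and $A$ is bounded, which leaves finitely many possibilities for $R$.

By \eqref{e.growth} again, as $R$ runs through $\cR_q$, the number $\tau_R(x)$ goes from $-\infty$ to $+\infty$ by uniformly bounded steps. This gives $a_0$, and cocompactness follows from (M1).

Let $L\subset W$ be compact, and let $\mathcal E$ be the finite set of $R$ such that $D_R(a_0)$ meets $L$. If $gL$ meets $L$, then $g\mathcal E$ meets $\mathcal E$. By Lemma~\ref{l.free} this happens for finitely many $g$. Hence the action is properly discontinuous. It is free because $G$ is torsion-free.
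\end{proof}

Thus $M=G\backslash W$ is a closed $3$-manifold with universal cover $W$ and fundamental group $G$, and $\widetilde\Phi$ descends to a flow $\Phi$ on $M$. The orbit space of $\widetilde\Phi$ is $\cP$, and the induced action on it is $\rho$. We endow $M$ with a smooth structure and a Riemannian distance, which we lift to $W$.

\section{From a strong Markovian action to a pseudo-Anosov flow and a Markov partition}\label{s.flow}

We keep an arbitrary positive weight and an arbitrary cut. The goal of this section is to prove Items (1)--(3) of Theorem~\ref{t.main} for the flow $\Phi$ that we have just constructed.

\subsection{Lifting the rectangles}
The graphs of the functions $\tau_R$ need not appear along the flow in the right order. We correct this as follows.

\begin{prop}\label{p.sections}
The formula
$$\sigma_R(x)=\log\sum_{S\preceq R}\beta_S(x)\,e^{\tau_S(x)}$$
defines continuous functions $\sigma_R:R\to\RR$. They satisfy $\sigma_{gR}(gx)=\sigma_R(x)+c_g(x)$ and $\sigma_R=\tau_R+O(1)$. If $S\prec R$, then $\sigma_S<\sigma_R$ on $S\cap R$.
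\end{prop}

\begin{proof}
Fix $R$. Let $x\in R$ and let $q\subset R$ be a germ at $x$. To each $S\preceq R$ with $\beta_S(x)\neq0$, assign a rectangle $S'\in\cN(S)\cap\cR_q$. If $S'\succeq R$, then $d(S,R)\leq d(S,S')\leq N_1$, which concerns finitely many $S$. Otherwise $S'\prec R$. The pairs $(S,S')$ with $S'\in\cN(S)$ form finitely many orbits, so \eqref{e.growth} gives
$$\tau_S(x)\leq\tau_{S'}(x)+C\leq\tau_R(x)-d(S',R)+2C.$$
Each $S'\in\cR_q$ is assigned at most $N_1$ times. Hence the terms with $d(S',R)>n$ add up to at most $Ce^{-n}e^{\tau_R(x)}$, for a larger $C$. The other terms come from a finite set of rectangles $S$ which does not depend on $x$. So the series converges uniformly on $R$, and its sum is at least $e^{\tau_R}$.

Equivariance follows from \eqref{e.equiv}, and together with (M1) it implies $\sigma_R=\tau_R+O(1)$. Finally, if $S\prec R$ and $x\in S\cap R$, then the sum for $R$ contains all the terms of the sum for $S$, and also the positive term $\beta_R(x)e^{\tau_R(x)}$.
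\end{proof}

Let $\widehat R\subset W$ be the graph of $\sigma_R$, so that $g\widehat R=\widehat{gR}$. Fix $a_1$ such that $\sigma_R-\sigma_S\leq a_1$ on $S\cap R$ whenever $d(S,R)=1$. For a germ $q$ at $x$, the orbit over $x$ crosses the graphs $\widehat R$, $R\in\cR_q$, in increasing order. The crossing times go from $-\infty$ to $+\infty$, with gaps at most $a_1$.

\subsection{The flow is pseudo-Anosov}

\begin{prop}\label{p.pA}
The flow $\Phi$ is a topological pseudo-Anosov flow. Its stable and unstable foliations lift to $\cF^s\times\RR$ and $\cF^u\times\RR$.
\end{prop}

\begin{proof}
These two foliations of $W$ are $G$-invariant, so they descend to $M$. Their singular set is a closed, invariant and locally finite union of orbits. Its image in $M$ is a compact $1$-manifold, hence a finite union of periodic orbits. This gives Item (1) of Definition~\ref{d.flow}.

\step{Convergence along the leaves.}
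Being forward asymptotic up to reparametrization is an equivalence relation on orbits. Every segment of $\cF^s$ is a finite union of segments, each contained in a member of $\cR$. So it suffices to consider two points $x,y$ on a horizontal leaf of some $R_0$.

Let $R_{n+1}$ be an immediate successor of $R_n$ containing $x$, and hence $y$. Put $t_n=\sigma_{R_n}(x)$ and $t'_n=\sigma_{R_n}(y)$. In the natural coordinates of $R_n$, the points $x$ and $y$ are $2^{-n}$-close. Up to the action of $G$, there are only finitely many graphs $\widehat{R_n}$ and finitely many functions $\sigma_{R_{n+1}}-\sigma_{R_n}$. Uniform continuity therefore gives
$$\dist\big((x,t_n),(y,t'_n)\big)\to0,\qquad (t_{n+1}-t_n)-(t'_{n+1}-t'_n)\to0 .$$
Since the gaps are at most $a_1$, the piecewise affine reparametrization sending $t_n$ to $t_n'$ makes the two orbits forward asymptotic. The case of $\cF^u$ is symmetric.

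\step{Expansivity.}
The compact sets $D'_R=\widetilde\Phi^{[0,a_1]}(\widehat R)$ form an invariant family, which is locally finite by Proposition~\ref{p.proper}. So each $p\in W$ has a neighborhood which meets only those $D'_R$ that contain $p$. By cocompactness there is $\delta>0$ such that the sets $D'_R$ meeting any given set of diameter at most $\delta$ have a common point.

Suppose that $\dist(\widetilde\Phi^tp,\widetilde\Phi^{h(t)}p')<\delta$ for all $t$, where $h$ is an increasing homeomorphism and $p,p'$ lie over $x,y$. We claim that $x=y$.

Choose germs $q$ at $x$ and $q'$ at $y$. At time $t$, record the last member of $\cR_q$ whose graph has been reached by $\widetilde\Phi^tp$, and the last member of $\cR_{q'}$ whose graph has been reached by $\widetilde\Phi^{h(t)}p'$. This pair runs through a sequence $(R_k,S_k)_{k\in\ZZ}$. The sequences $(R_k)$ and $(S_k)$ are non-decreasing and exhaust $\cR_q$ and $\cR_{q'}$. At the instant when the index changes from $k$ to $k+1$, the first point lies in $D'_{R_k}\cap D'_{R_{k+1}}$ and the second lies in $D'_{S_k}\cap D'_{S_{k+1}}$. So the sets $Q_k=R_k\cap S_k$ satisfy $Q_k\cap Q_{k+1}\neq\emptyset$.

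Let $z\in Q_j\cap\dots\cap Q_k$ and $z'\in Q_k\cap Q_{k+1}$. The vertical leaf of $z$ and the horizontal leaf of $z'$ cross in $R_k$, and they also cross in $S_k$. By (P2) they do so at the same point $z''$. For $j\leq i\leq k$ we have $R_i\preceq R_k\preceq R_{k+1}$, so $z''\in R_i\cap R_{k+1}$. The same holds for the rectangles $S_i$. Hence $z''\in Q_j\cap\dots\cap Q_{k+1}$. By induction and compactness, $\bigcap_kQ_k\neq\emptyset$. By Lemma~\ref{l.order}(2), this means that $x=y$.

Thus $p'=\widetilde\Phi^sp$ for some $s$. If $h(0)=0$, then $\dist(p,p')<\delta$, and by cocompactness $|s|$ is as small as we like when $\delta$ is small. Finally, for small $\delta$, two parametrized orbits which stay $\delta$-close in $M$ have lifts which stay $\delta$-close in $W$. This gives Item (3) of Definition~\ref{d.flow}.
\end{proof}

\subsection{The Markov partition}

\begin{prop}\label{p.partition}
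The family $\mathcal M=\{\widehat R:R\in\cR\}$ is a reduced Markov partition of $\Phi$.
\end{prop}

\begin{proof}
The group $G$ permutes $\mathcal M$ freely and with finitely many orbits. Distinct overlapping rectangles are comparable, so their graphs are disjoint by Proposition~\ref{p.sections}. Every orbit segment of length $a_1$ meets a graph.

Let $x\in\partial^sR\cap\Int S$. Then $R$ and $S$ are distinct and overlap. If $R\prec S$, the vertical leaf of $x$ in $S$ would lie in $R$, which is impossible. So $S\prec R$ and $\sigma_S(x)<\sigma_R(x)$. Hence the positive orbit of the stable boundary of $\widehat R$ misses the interior of $\widehat S$. The unstable boundary is treated symmetrically. Finally, by (M2) no member of $\cR$ is contained in another, so $\mathcal M$ is reduced.
\end{proof}

This proves Items (1)--(3) of Theorem~\ref{t.main}, with $h$ the identity.

\section{From a non-singular strong Markovian action to an invariant $C^1$ structure}\label{s.C1}

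We now assume that the foliations have no singularities. This section is devoted to the following result.

\begin{prop}\label{p.C1}
There is a $C^1$ structure on $\cP$, given by charts sending $\cF^s$ and $\cF^u$ to the horizontal and vertical foliations, for which $G$ acts by diffeomorphisms. Moreover, there are $\lambda\in(0,1)$ and an equivariant family of continuous norms $|\cdot|_R$ on $T\cF^s|_R$ and on $T\cF^u|_R$ such that, over $S\cap R$ with $S\preceq R$,
$$|v|_R\leq C\lambda^{d(S,R)}|v|_S\quad(v\in T\cF^s),\qquad |w|_S\leq C\lambda^{d(S,R)}|w|_R\quad(w\in T\cF^u).$$
\end{prop}

\subsection{Lipschitz weights}
Let $\cP^\circ=\bigcup_{R\in\cR}\Int R$.

\begin{lemm}\label{l.countable}
The set $\cP\setminus\cP^\circ$ is countable.
\end{lemm}

\begin{proof}
Let $x\notin\cP^\circ$. Take a germ $q$ at $x$ and write $\cR_q=(R_n)_{n\in\ZZ}$ in increasing order. By (P2), only countably many points lie both on a horizontal side and on a vertical side of members of $\cR$. Excluding these, and using symmetry, we may assume that $x$ lies on a horizontal side $e_n$ of $R_n$ for every $n$.

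The rectangle $R_{n+1}$ is the only immediate successor of $R_n$ which contains $e_n$. So $(R_{n+1},e_{n+1})$ is obtained from $(R_n,e_n)$ by a fixed equivariant rule. Such pairs form finitely many orbits, and a bi-infinite orbit of a self-map of a finite set is periodic. Hence there are $k\geq1$ and $g_n\in G$ with $(R_{n+k},e_{n+k})=g_n(R_n,e_n)$. Applying the rule and Lemma~\ref{l.free}, we get $g_{n+1}=g_n$. Therefore $\{x\}=\bigcap_{n\in\ZZ}g_0^nR_0$, and there are countably many choices for $(g_0,R_0)$.
\end{proof}

Call a function on $\cP$ \emph{Lipschitz} if it is Lipschitz on each $R\in\cR$ in natural coordinates. Since changes of coordinates are affine, it suffices to check this near each germ $q$, in the coordinates of one member of $\cR_q$. A weight is \emph{Lipschitz} if each $\beta_T$ is. In that case, the Lipschitz constants of $\beta_T$ on the members of $\cN(T)$ are uniformly bounded.

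By a \emph{small box} centered at $z$ we mean a rectangle $Q\cong[-1,1]^2$ with center $z$, each of whose four quarters is contained in a member of $\cR$. By (M3), these form a basis of neighborhoods of $z$.

\begin{lemm}\label{l.lipschitz}
There is a positive Lipschitz weight $\beta^0$.
\end{lemm}

\begin{proof}
Let $Q$ be a small box with coordinates $(u,v)$. By Lemma~\ref{l.countable}, each of the four open half-axes of $Q$ contains a point interior to some $T\in\cR$. This $T$ overlaps the members of $\cR$ which contain the two neighboring quarters.

Let $f_1(u)$ be equal to $1$ near $0$ and to $0$ near $\pm1$. We require it to vary only on two short intervals around the chosen points of the horizontal axis, and to be affine there in the natural coordinate of the corresponding $T$. Define $f_2(v)$ in the same way. Then $f_1(u)f_2(v)$, extended by zero, is Lipschitz, is supported in $Q$, and equals $1$ near the center. Finite sums of such functions give the desired weight.
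\end{proof}

\subsection{A cocycle along the unstable leaves}
Let $\beta$ be a Lipschitz weight, not necessarily positive. Let $\theta$ be a cut, and let $\tau_R$ and $c_g$ be given by \eqref{e.defc}.

\begin{lemm}\label{l.delta}
Fix $R\in\cR$. On the set of pairs $(x,y)$ lying on a common vertical leaf of $R$, the series
$$\Delta(x,y)=\sum_T\big(\beta_T(x)\theta_T(x)-\beta_T(y)\theta_T(y)\big)$$
converges absolutely and uniformly. In particular, $\Delta$ is continuous on this set.
\end{lemm}

\begin{proof}
Discard the finitely many $T$ which violate \eqref{e.cut} with respect to $R$. If the term of $T$ is non-zero, then $\beta_T\theta_T$ is non-zero at $x$ or at $y$. By \eqref{e.cover}, that point lies in some $S\in\cN(T)$ with $S\preceq R$. Then $S$ contains both points, so $\theta_T(x)=\theta_T(y)=1$. Moreover, $x$ and $y$ are $2^{-d(S,R)}$-close in the natural coordinates of $S$. So the term is at most $C2^{-d(S,R)}$ in absolute value.

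For each $n$, at most two rectangles $S$ with $d(S,R)=n$ contain the leaf, and each of them accounts for at most $N_1$ terms. Hence the terms with $d(S,R)>n$ add up to at most $C2^{-n}$. The others come from a finite set of rectangles $T$ which does not depend on $(x,y)$.
\end{proof}

The series which defines $\Delta$ does not involve $R$. This is what will make the measures match across the sides of the rectangles. From the definitions, $\Delta$ is additive along vertical leaves and
$$\Delta(gx,gy)=\Delta(x,y)-c_g(x)+c_g(y).$$

Choose equivariantly a horizontal side of each $R$. For $x\in R$, let $x_R$ be the point of this side on the vertical leaf of $x$, and put
$$\psi_R(x)=\tau_R(x_R)+\Delta(x_R,x).$$
This function is continuous on $R$. For $x,y$ on a vertical leaf of $R$ we have
\begin{equation}\label{e.psi}
\psi_R(y)=\psi_R(x)+\Delta(x,y),\qquad \psi_{gR}(gx)=\psi_R(x)+c_g(x).
\end{equation}
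Comparing with \eqref{e.equiv} and using (M1), we get $\psi_R=\tau_R+O(1)$ on $R$.

For $S\preceq R$, the function $\varphi_{SR}=\psi_R-\psi_S$ is constant along the vertical leaves of $S\cap R$, so it is a continuous function on $I_S$. These functions are equivariant. They satisfy $\varphi_{S'R}=\varphi_{S'S}+\varphi_{SR}$ on $I_{S'}$ when $S'\preceq S\preceq R$.

\begin{lemm}\label{l.distortion}
On $S\cap R$ we have $\varphi_{SR}=b_{SR}+O(1)$. The oscillation of $\varphi_{SR}$ on $I_S$ is bounded independently of $S$ and $R$.
\end{lemm}

\begin{proof}
The first assertion follows from Lemma~\ref{l.count}. Let $x,y$ lie on a horizontal leaf of $S\cap R$. If $S'\in\cN(T)\cap[S,R]$, then $|\beta_T(x)-\beta_T(y)|\leq C2^{-d(S,S')}$. Each $S'$ accounts for at most $N_1$ rectangles $T$. Summing over $S'\in[S,R]$ gives $|b_{SR}(x)-b_{SR}(y)|\leq4CN_1$.
\end{proof}

\subsection{Conformal measures}
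The following proposition is the point where non-transitivity has to be dealt with.

\begin{prop}\label{p.measures}
For a suitable Lipschitz weight $\beta$, there is an equivariant family of finite, non-zero, positive Borel measures $\mu_R$ on $I_R$ such that, for all $R\in\cR$,
\begin{equation}\label{e.conformal}
\mu_R=\sum_{S\,:\ d(S,R)=1}e^{-\varphi_{SR}}\mu_S .
\end{equation}
\end{prop}

\begin{proof}
Consider the finite directed graph whose vertices are the orbits of rectangles, with an arrow from the orbit of $R$ to the orbit of each immediate predecessor of $R$. A \emph{terminal class} is a strongly connected component from which no arrow leaves. We regard it as an invariant subset of $\cR$. Every rectangle has a predecessor in a terminal class. If $R$ lies in a terminal class $\cC$, then all its predecessors lie in $\cC$, and they include a translate of each member of $\cC$.

Let $\gamma_T$ be equal on $T$ to the distance to $\partial T$ in natural coordinates, and to $0$ outside $T$. This function is Lipschitz. For a terminal class $\cC$, let $\gamma^{\cC}$ be the weight given by $\gamma_T$ for $T\in\cC$ and by $0$ for $T\notin\cC$. Let $m$ bound the number of immediate predecessors of a rectangle, and fix $\kappa>\log m$. We look for $\beta$ of the form
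$$\beta=\kappa\beta^0-\sum_{\cC}t_{\cC}\,\gamma^{\cC},\qquad t_\cC\in\RR .$$

Let $b^0_{SR}$ be the sum $b_{SR}$ for the weight $\beta^0$. On $S\cap R$ it lies between $d(S,R)$ and $C(d(S,R)+1)$. Suppose that $x\in S\cap R$, that $\gamma_T(x)\neq0$, and that $\cN(T)$ meets $[S,R]$. Then $T$ belongs to $\cR_q$ for every germ $q$ at $x$, and it is within distance $N_1$ of $[S,R]$. At most $2N_1$ such rectangles lie outside $[S,R]$. So Lemma~\ref{l.distortion} gives, on $S\cap R$,
\begin{equation}\label{e.potential}
\varphi_{SR}=\kappa\, b^0_{SR}-\sum_{\cC}t_{\cC}\,\Gamma^{\cC}_{SR}+O(1),\qquad\text{where }\ \Gamma^{\cC}_{SR}=\sum_{T\in[S,R]\cap\cC}\gamma_T .
\end{equation}
The error term may depend on the parameters $t_\cC$, but not on $S$ and $R$. If $R\in\cC$, then $[S,R]\subset\cC$, so only the parameter $t_\cC$ appears in the main term.

\step{Choice of the parameters.}
Fix a terminal class $\cC$ and $R\in\cC$. Define the pressure
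$$P(t)=\limsup_{n\to\infty}\frac1n\log\sum_{S\,:\ d(S,R)=n}\ \sup_{S\cap R}\ \exp\big(-\kappa\, b^0_{SR}+t\,\Gamma^{\cC}_{SR}\big).$$
Since $0\leq\Gamma^\cC_{SR}\leq n+1$, the function $P$ is finite and Lipschitz. Also $P(0)\leq\log m-\kappa<0$. Let us show that $P(t)\to+\infty$ as $t\to+\infty$.

By Lemma~\ref{l.countable}, there is a vertical leaf of $R$, other than a side, whose endpoints are interior to some $T_1,T_2\in\cR$. Take $S\prec R$ containing this leaf, with $d(S,R)$ large. Then $S$ misses $\partial^uR$. It overlaps $T_1$ and $T_2$, and by Lemma~\ref{l.order} it precedes both of them. So the endpoints of the leaf are not in $\partial^sS$, and $R$ misses $\partial^sS$. These two properties pass to the predecessors of $S$, one of which is a translate $gR$ of $R$.

It follows that $gR\cap g^{-1}R$ is a compact subset of $\Int R$, on which $\gamma_R\geq\eta$ for some $\eta>0$. Let $k=d(gR,R)$. For $0<j<n$, the set $g^nR\cap R$ lies in $g^j(gR\cap g^{-1}R)$. Hence $\Gamma^\cC_{g^nR,R}\geq(n-1)\eta$ on it. As $d(g^nR,R)=nk$, we get $P(t)\geq t\eta/k-C\kappa$ for $t\geq0$.

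We can therefore choose $t_\cC$ with $P(t_\cC)=0$. We do this for each terminal class. The weight $\beta$ is now fixed.

\step{The measures on a terminal class.}
Consider the equivariant families $(\mu_R)_{R\in\cC}$ of positive measures whose masses, summed over a set of representatives of the orbits, add up to $1$. They form a convex set which is compact in the weak-$*$ topology. The right-hand side of \eqref{e.conformal} defines a weak-$*$ continuous operator $\mathcal L$. It does not vanish on this set, because every member of $\cC$ has a translate which is an immediate predecessor of a member of $\cC$.

The Schauder--Tychonoff theorem, applied to $\mathcal L$ followed by normalization, gives $\mu$ and $\Lambda>0$ with $\mathcal L\mu=\Lambda\mu$. By iteration,
$$\Lambda^n\mu_R=\sum_{S\,:\ d(S,R)=n}e^{-\varphi_{SR}}\mu_S .$$
By strong connectedness all the $\mu_R$ are non-zero. So their masses are bounded above and away from zero. Take total masses in this identity, for the rectangle $R$ used to define $P$. By Lemma~\ref{l.distortion} and \eqref{e.potential}, we obtain $\log\Lambda=P(t_\cC)=0$. Thus \eqref{e.conformal} holds on $\cC$.

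\step{The measures on the other rectangles.}
If $R$ belongs to no terminal class, put
$$\mu_R=\sum_Se^{-\varphi_{SR}}\mu_S,$$
where the sum is over those $S\prec R$ such that $S$ is the only member of $[S,R]$ lying in a terminal class. This sum is not empty. For such $S$, \eqref{e.potential} gives $\varphi_{SR}\geq\kappa\,d(S,R)-C$. There are at most $m^n$ of them at distance $n$, and $me^{-\kappa}<1$. So $\mu_R$ is finite and non-zero. Grouping the terms according to the immediate predecessor of $R$ which belongs to $[S,R]$, we obtain \eqref{e.conformal}.
\end{proof}

\begin{lemm}\label{l.contraction}
The measures $\mu_R$ have full support and no atoms. There is $\lambda\in(0,1)$ such that, for $S\preceq R$, we have $\mu_R=e^{-\varphi_{SR}}\mu_S$ on $I_S$ and $e^{-\varphi_{SR}}\leq C\lambda^{d(S,R)}$.
\end{lemm}

\begin{proof}
Fix $R$. For $S\preceq R$ let $w(S)=\int e^{-\varphi_{SR}}\,d\mu_S>0$. By \eqref{e.conformal}, $w(S)$ is the sum of $w(S')$ over the immediate predecessors $S'$ of $S$. By Lemma~\ref{l.distortion} and (M1), there is a uniform $\eta\in(0,1)$ with $w(S')\geq\eta\,w(S)$ for each of them. There are at least two such $S'$, so $w(S')\leq(1-\eta)w(S)$. Hence $w(S)\leq C\lambda^{d(S,R)}$ with $\lambda=1-\eta$. By Lemma~\ref{l.distortion}, a bound of the same form holds for $e^{-\varphi_{SR}}$.

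Now $\mu_R=\sum_{d(S,R)=n}e^{-\varphi_{SR}}\mu_S$, and a point of $I_R$ lies in at most two of these intervals $I_S$. So $\mu_R$ has no atoms, and it coincides with $e^{-\varphi_{SR}}\mu_S$ on $I_S$. It has full support because the intervals $I_S$ have positive mass and become arbitrarily small.
\end{proof}

\subsection{The charts}

\begin{proof}[Proof of Proposition~\ref{p.C1}]
Identify each horizontal leaf of $R$ with $I_R$, and endow it with the measure $\nu_R=e^{\psi_R}\mu_R$. If $S\prec R$, then $\nu_S=\nu_R$ on the horizontal leaves of $S\cap R$, by Lemma~\ref{l.contraction}.

Suppose now that a horizontal segment $J$ lies in two rectangles $R$ and $R'$, which need not overlap. A point of $J\cap\cP^\circ$ is interior to some $T$, and $T$ overlaps both $R$ and $R'$. So $\nu_R=\nu_T=\nu_{R'}$ near this point. By Lemma~\ref{l.countable} and the absence of atoms, $\nu_R=\nu_{R'}$ on $J$.

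We thus obtain a locally finite measure $\nu$ on each leaf of $\cF^s$, with full support and without atoms. By \eqref{e.psi} it has two properties. First,
\begin{equation}\label{e.nug}
g^*\nu=e^{c_g}\nu\qquad\text{for all }g\in G.
\end{equation}
Second, if $H$ is the holonomy along $\cF^u$ between two horizontal leaves of a member of $\cR$, then $H^*\nu$ has density $e^{\Delta(x,Hx)}$ with respect to $\nu$.

Let $Q$ be a small box centered at $z$. For $y\in Q$, let $\bar y$ be the point of the horizontal axis on the vertical leaf of $y$. Let $u_Q(y)$ be the signed $\nu$-length of the segment from $z$ to $\bar y$. Applying the second property in each quarter, we find that along every horizontal leaf of $Q$
\begin{equation}\label{e.density}
d\nu=e^{\Delta(\bar y,y)}\,|du_Q| .
\end{equation}
By Lemma~\ref{l.delta}, this density is continuous on each closed quarter. It is given by the same series on all four quarters, so it is continuous on $Q$.

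Exchanging $\cF^s$ and $\cF^u$ reverses $\prec$ and preserves Definition~\ref{d.family}. So the same construction gives measures on the leaves of $\cF^u$, and a function $v_Q$ which is constant along the horizontal leaves of $Q$. The pair $(u_Q,v_Q)$ is a homeomorphism from $\Int Q$ onto an open rectangle of $\RR^2$.

In these charts, both the changes of charts and the elements of $G$ have locally the form $(u,v)\mapsto(f_1(u),f_2(v))$. Restrict such a map to one horizontal leaf. By \eqref{e.nug} and \eqref{e.density}, the monotone function $f_1$ pulls back Lebesgue measure to a measure with positive continuous density. So $f_1$ is a $C^1$ diffeomorphism, and likewise $f_2$. This gives the invariant $C^1$ structure.

Finally, by \eqref{e.density}, $\mu_R=e^{-\psi_R}\nu$ is the length measure of a continuous norm $|\cdot|_R$ on $T\cF^s|_R$. These norms are equivariant. They satisfy $|v|_R=e^{-\varphi_{SR}}|v|_S$ over $S\cap R$, so Lemma~\ref{l.contraction} gives the first inequality. The second one is symmetric.
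\end{proof}

\section{From an invariant $C^1$ structure to a smooth Anosov flow}\label{s.smooth}

\subsection{End of the proof of the main theorem}
We use two classical results about non-singular $C^1$ vector fields on a closed manifold.
\begin{enumerate}[label=(\alph*)]
\item If the linearized flow on the normal bundle of the orbits preserves a continuous splitting into a uniformly contracted and a uniformly expanded subbundle, then the vector field is Anosov \cite{Do}.
\item Every vector field which is sufficiently $C^1$-close to an Anosov vector field is Anosov and is orbitally equivalent to it (see \cite{Ro,FH}).
\end{enumerate}

\begin{proof}[Proof of Item (4) of Theorem~\ref{t.main}]
Endow $\cP$ with the structure of Proposition~\ref{p.C1}. Choose a new positive weight and a new cut, both of class $C^1$ (Lemma~\ref{l.cut}), and carry out the construction of Subsection~\ref{ss.W} with them. The sums \eqref{e.defc} are locally finite, so the functions $c_g$ are $C^1$. Hence $M$ is a $C^1$ manifold and $\Phi:\RR\times M\to M$ is a $C^1$ map. By Section~\ref{s.flow}, Items (1)--(3) hold for $\Phi$.

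\step{Hyperbolicity.}
The normal bundle of $\widetilde\Phi$ is the pullback of $T\cP=T\cF^s\oplus T\cF^u$, and the linearized flow acts as the identity on $T_x\cP$. Choose a continuous $G$-invariant norm on this bundle. By (M1) and compactness, over the box $D_R(a_0)$ it is comparable to $|\cdot|_R$ on each summand, uniformly in $R$.

Let $(x,t)\in W$ and $s>0$, and let $q$ be a germ at $x$. By Proposition~\ref{p.proper}, there are $S,R\in\cR_q$ with $(x,t)\in D_S(a_0)$ and $(x,t+s)\in D_R(a_0)$. By \eqref{e.growth}, if $s$ is large then $S\prec R$ and $d(S,R)\geq s/C-C$. Proposition~\ref{p.C1} now shows that the linearized flow uniformly contracts $T\cF^s$ and uniformly expands $T\cF^u$.

\step{A $C^1$ generator.}
A priori the generator of $\Phi$ is only continuous. We improve it by Hart's argument \cite{Ha}. By Whitney's theorems, we may regard $M$ as a $C^\infty$ submanifold of some $\RR^N$, compatibly with its $C^1$ structure. Let $r$ be a smooth retraction of a tubular neighborhood onto $M$. Put
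$$m_\epsilon(p)=\frac1\epsilon\int_0^\epsilon\Phi^t(p)\,dt,\qquad H=r\circ m_\epsilon .$$
As $\epsilon\to0$, the map $H$ tends to the identity in the $C^1$ topology. So for small $\epsilon$ it is a $C^1$ diffeomorphism of $M$. The flow $H\circ\Phi^t\circ H^{-1}$ is generated by the vector field $Y$ given by
$$Y(H(p))=Dr\big(m_\epsilon(p)\big)\cdot\frac{\Phi^\epsilon(p)-p}{\epsilon}.$$
The right-hand side is $C^1$ in $p$, so $Y$ is $C^1$. Since $H$ is a $C^1$ conjugacy, $Y$ is non-singular and satisfies the hypothesis of (a). Hence $Y$ is Anosov.

\step{A $C^\infty$ generator.}
By (b), any $C^\infty$ vector field which is sufficiently $C^1$-close to $Y$ generates an Anosov flow orbitally equivalent to $\Phi$. An orbital equivalence preserves the property of being forward or backward asymptotic up to reparametrization. So it sends $F^s$ and $F^u$ to the weak stable and unstable foliations. It therefore carries the bifoliated plane, the action and the Markov partition of $\Phi$ to those of the smooth flow, for which Items (1)--(4) all hold.
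\end{proof}

\subsection{Proof of the corollaries}
Corollary~\ref{c.iff} follows at once from Theorems~\ref{t.main} and~\ref{t.iak}.

\begin{proof}[Proof of Corollary~\ref{c.smooth}]
Let $\Psi$ be a topological Anosov flow on a closed $3$-manifold $N$, with bifoliated plane $\cP$ and fundamental group $G$. By Theorems~\ref{t.iak} and~\ref{t.main}, there is a $C^\infty$ Anosov flow $\Phi$ on a closed manifold $M$ with the same bifoliated plane and the same action of $G$. It remains to apply Barbot's theorem \cite{Ba}, which says that these data determine the flow. We recall the standard averaging argument, to make clear that it needs neither smoothness nor orientability.

The quotient by $G$ of the fibered product $\widetilde N\times_{\cP}\widetilde M$ is a principal $\RR$-bundle over $N$, so it has a section. This gives a continuous equivariant map $f:\widetilde N\to\widetilde M$ covering the identity of $\cP$. Write
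$$f(\widetilde\Psi^tp)=\widetilde\Phi^{\alpha(p,t)}f(p).$$
The function $\alpha$ is continuous and $G$-invariant. The map $f$ is proper, because both actions are properly discontinuous and cocompact. Also, $\widetilde\Psi^tp$ tends to infinity as $t\to\infty$, uniformly for $p$ in a compact fundamental domain. Hence there is $t_0>0$ with $|\alpha(p,t_0)|\geq1$ for all $p$. By connectedness, $\alpha(\cdot,t_0)$ has constant sign. Set
$$F(p)=\widetilde\Phi^{\,\frac1{t_0}\int_0^{t_0}\alpha(p,s)\,ds}f(p).$$
As $p$ moves along its orbit at unit speed, $F(p)$ moves along its own orbit at speed $\alpha(p,t_0)/t_0$. So $F$ is a continuous equivariant bijection. It descends to a homeomorphism $N\to M$ which sends orbits to orbits, and which either preserves all their orientations or reverses all of them. Thus $\Psi$ is orbitally equivalent to $\Phi$ or to its time reversal, and both are $C^\infty$ Anosov flows.
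\end{proof}

\end{document}
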